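\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\is}{\coloneqq}
\newcommand{\Dcpo}{\mathbf{Dcpo}}
\newcommand{\Val}{\mathsf{V}}
\newcommand{\opens}[1]{\mathcal{O}(#1)}
\newcommand{\KX}{\mathsf{K}(X)}
\newcommand{\Null}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\ess}{\mathsf{ess}}
\newcommand{\spn}{\mathsf{span}}
\newcommand{\down}{{\downarrow}}
\newcommand{\cn}[1]{\mathbf{c}(#1)}
\newcommand{\dd}{\,\mathrm{d}}

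\begin{document}

\title[The Probabilistic Powerdomain Is Not Commutative]
      {The Probabilistic Powerdomain\\ Is Not Commutative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Continuous valuations form a strong monad on the category of dcpos. Fubini's
  equation is known to hold for them over continuous domains, and it is a
  long-standing question whether it holds over all dcpos, that is, whether the
  monad is commutative. We show that it is \emph{not}. The two iterated
  integrals of a Scott open set can be any two numbers in $(0,1]$, even when
  both variables range over the same spatial frame and are drawn from the same
  probability valuation. The proof assumes nothing beyond
  $\mathsf{ZF}$ with dependent choice.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The probabilistic powerdomain of \citet{jones-plotkin} is a strong monad $\Val$
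on the category $\Dcpo$ of directed-complete posets and Scott continuous maps.
It is \emph{commutative} precisely when
\begin{equation}\label{eq:fubini}
  \int_P \int_Q \chi_U(x,y) \dd\nu(y) \dd\mu(x)
  \quad=\quad
  \int_Q \int_P \chi_U(x,y) \dd\mu(x) \dd\nu(y)
\end{equation}
for all continuous valuations $\mu$ and $\nu$ on dcpos $P$ and $Q$ and all Scott
open sets $U \subseteq P \times Q$. In the semantics of probabilistic programs,
this is the law that allows two independent random choices to be made in either
order.

\citet{jones-thesis} proved \eqref{eq:fubini} for sets that are open in the
product of the two Scott topologies, which covers the case of continuous
domains. The corresponding monads on spaces and on locales are
commutative~\citep{fpr,vickers}. The Scott topology of a product, however, can
be strictly finer than the product topology; see \citet{compendium}, and
\citet{xu-ji} for recent examples. Commutativity on $\Dcpo$ is recorded as an
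open question by \citet{jlmz}, \citet{jmz} and \citet{gjt}, who work around it
by passing to commutative submonads of $\Val$. These include the minimal
valuations, the point-continuous valuations of \citet{heckmann}, and the
\emph{central} valuations, which are by definition those that satisfy
\eqref{eq:fubini} against every other valuation. \citet{gj} showed that not
every continuous valuation on a dcpo is point-continuous, so these results do
not decide the question. We are not aware of an earlier answer to it.

Here we give a negative answer. Parts of our proof resemble the treatment of the patch
frame by \citet{aet}, which builds on work of \citet{mhe-injective,mhe-patch}.
They construct the frame of Scott continuous nuclei directly, obtaining
arbitrary joins from finite compositions and directed joins, and they control a
large frame through a small basis of compact opens. Both devices have analogues here for the
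Scott closed subsets of a frame. The argument has four steps:
\begin{enumerate}
  \item We build a dcpo $E$ whose maximal elements are the points of the Cantor
    space, such that Haar measure induces a continuous valuation $\nu$ on $E$,
    and such that every null set $r$ of maximal elements is omitted by a Scott
    open set $G_r$ of full measure.
  \item On the frame $D$ of Scott open subsets of $E$, we consider the law
    $\mu_r$ of the union of $G_r$ with a random translate of a small dense open
    set. The valuations $\mu_r$ decrease as $r$ grows. Under their infimum
    $\mu$, a random open set has full measure, and yet it contains each given
    maximal element only with small probability. This contradicts
    \eqref{eq:fubini}, provided that $\mu$ is continuous.
  \item The continuity of $\mu$ amounts to finding \emph{one} null set that
    serves an arbitrarily large family of Scott closed subsets of $D$. We obtain
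    it as a union indexed by the countable basis of compact opens of the Cantor
    space.
  \item To see that this null set works, we have to show that a certain large
    join lies in a Scott closed set, although such sets need not be closed under
    binary joins. We show instead that the set is \emph{invariant} under a
    family of Scott continuous nuclei. Invariance passes to finite compositions,
    and therefore to the join.
\end{enumerate}

The counterexample is Theorem~\ref{thm:counterexample}. Our main result,
Theorem~\ref{thm:main}, determines how far \eqref{eq:fubini} can fail: for
probability valuations, the pairs of values taken by its two sides are exactly
$(0,0)$ and the elements of $(0,1]^2$. All of them occur with $P = Q$ a fixed
spatial frame and $\mu = \nu$.

We proceed in the following order. Section~\ref{sec:foundations} fixes our
setting, and Section~\ref{sec:valuations} recalls valuations and their two
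products. Section~\ref{sec:nuclei} derives the invariance principle from the
formula for joins of nuclei. Section~\ref{sec:translates} contains the measure
theory that we need. The dcpo $E$ and the valuation $\nu$ are constructed in
Section~\ref{sec:dcpo}, and the valuation $\mu$ in Section~\ref{sec:mu}. The
main results are proved in Section~\ref{sec:failure}.

Several ingredients have classical antecedents. The idea of a set whose sections
are large in one direction and small in the other is that of the example of
\citet{sierpinski}. That example uses the continuum hypothesis, and for bounded
functions and Lebesgue measure some such hypothesis is
necessary~\citep{friedman}. Small open sets that meet every rectangle of
positive measure come from the theorem of \citet{steinhaus}; see
\citet{erdos-oxtoby}. Prescribing a topology on the maximal elements of a dcpo
by attaching chains below them is a technique of \citet{johnstone} and
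\citet{zhao-xi}.

\section{Foundations}\label{sec:foundations}

Unlike \citet{aet}, we reason classically and impredicatively. Our proofs can be
carried out in $\mathsf{ZF}$ with dependent choice.

A \emph{dcpo} is a poset in which every directed subset has a join; directed
sets are nonempty. A map is \emph{Scott continuous} if it preserves directed
joins. A subset is \emph{Scott closed} if it is a lower set closed under
directed joins, and \emph{Scott open} if its complement is Scott closed. We
write $\opens{P}$ for the lattice of Scott open subsets of a dcpo $P$. Products
of dcpos are ordered componentwise and carry the Scott topology of that order.

A \emph{frame} is a complete lattice in which binary meets distribute over all
joins. It is \emph{spatial} if it is isomorphic to the topology of a space. In
particular, $\opens{P}$ is a spatial frame, and so it is again a dcpo.

\begin{lemma}\label{lem:membership}
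  For any dcpo $P$, the \emph{membership set}
  \[ M_P \quad\is\quad \{ (W,x) \in \opens{P} \times P \mid x \in W \} \]
  is Scott open, and $\eta(x) \is \{ W \in \opens{P} \mid x \in W \}$ defines a
  Scott continuous map $\eta : P \to \opens{\opens{P}}$.
\end{lemma}
\begin{proof}
  Clearly $M_P$ is an upper set. Let $(W_i,x_i)_{i \in I}$ be directed with
  $\bigvee_i x_i \in \bigcup_i W_i$. Then $\bigvee_i x_i \in W_j$ for some $j$,
  and hence $x_k \in W_j$ for some $k$. Any member of the family above the
  $j$th and the $k$th lies in $M_P$. The set $\eta(x)$ is Scott open because
  joins in $\opens{P}$ are unions, and $\eta$ preserves directed joins because
  each $W$ is Scott open.
\end{proof}

\begin{convention}
  Throughout, $X$ is the Cantor space $\{0,1\}^{\mathbb{N}}$, regarded as a
  group under coordinatewise addition modulo $2$. We denote by $\lambda$ its
  completed Haar probability measure, by $\Null$ the set of null subsets of $X$,
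  and by $\KX$ the countable basis of compact open subsets of $X$.
\end{convention}

Since $\KX$ is countable, $\lambda$ takes directed unions of open sets to
suprema. Dually, it takes filtered intersections of closed sets to infima.

\begin{definition}[Self-supporting set]
  A closed set $F \subseteq X$ is \emph{self-supporting} if
  $\lambda(F \cap K) > 0$ for every $K \in \KX$ that meets $F$.
\end{definition}

\begin{lemma}\label{lem:support}
  Every closed set $F_0 \subseteq X$ has a self-supporting closed subset of the
  same measure.
\end{lemma}
\begin{proof}
  Remove from $F_0$ the countably many $K \in \KX$ with
  $\lambda(F_0 \cap K) = 0$.
\end{proof}

\section{Valuations}\label{sec:valuations}

\begin{definition}[Continuous valuation]
  A \emph{valuation} on a space is a monotone map $\mu$ from its open sets to
  $[0,1]$ such that $\mu(\emptyset) = 0$ and
  \[ \mu(U \cup V) + \mu(U \cap V) = \mu(U) + \mu(V). \]
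  It is \emph{continuous} if it takes directed unions to suprema, and it is a
  \emph{probability valuation} if it gives the whole space the value $1$. For a
  dcpo $P$, we denote by $\Val(P)$ the dcpo of continuous valuations on its
  Scott topology, ordered pointwise.
\end{definition}

There are variants of $\Val$ in which the total mass is required to be $1$, or
is allowed to be unbounded. Our counterexamples consist of probability
valuations, so they apply to these variants too.

We write $\delta_x$ for the point mass at $x$, and
$g_*\mu \is \mu \circ g^{-1}$ for the image of $\mu$ under a continuous map
$g$. The integral of a lower semicontinuous function $h$ with values in $[0,1]$
is given by the formula
\[ \int h \dd\mu \quad\is\quad \int_0^1 \mu\{ x \mid h(x) > c \} \dd c. \]
It is immediate that the integral is linear in $\mu$ and that
$\int h \dd(g_*\mu) = \int h \circ g \dd\mu$. For continuous $\mu$, it vanishes
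if and only if $\mu\{ x \mid h(x) > 0 \} = 0$.

\begin{definition}[The two products]\label{defn:products}
  Let $\mu \in \Val(P)$ and $\nu \in \Val(Q)$. For a Scott open set
  $U \subseteq P \times Q$, with sections $U_x \is \{ y \mid (x,y) \in U \}$ and
  $U^y \is \{ x \mid (x,y) \in U \}$, we put
  \[
    (\mu \ltimes \nu)(U) \is \int_P \nu(U_x) \dd\mu(x),
    \qquad
    (\mu \rtimes \nu)(U) \is \int_Q \mu(U^y) \dd\nu(y).
  \]
\end{definition}

These are the two sides of \eqref{eq:fubini}. Both are continuous valuations on
$P \times Q$, and they are the values at $(\mu,\nu)$ of the two double strengths
of $\Val$. Thus $\Val$ is commutative if and only if
$\mu \ltimes \nu = \mu \rtimes \nu$ for all $\mu$ and
$\nu$~\citep{jones-thesis,jlmz}. The two products always have the same null
open sets:

\begin{lemma}\label{lem:vanish}
  We have $(\mu \ltimes \nu)(U) = 0$ if and only if $(\mu \rtimes \nu)(U) = 0$.
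\end{lemma}
\begin{proof}
  By symmetry, it is enough to prove one implication. Suppose that
  $(\mu \rtimes \nu)(U) = 0$, so that the open set
  $B \is \{ y \mid \mu(U^y) > 0 \}$ is $\nu$-null. Let $A$ be the union of all
  $\mu$-null open sets. These form a directed family, so $\mu(A) = 0$. If
  $x \notin A$ and $y \in U_x$, then $U^y$ is an open set containing $x$, and so
  $y \in B$. Hence $\nu(U_x) = 0$ for all $x \notin A$, which gives
  $(\mu \ltimes \nu)(U) = 0$.
\end{proof}

\section{Joins of Scott continuous nuclei and invariant sets}\label{sec:nuclei}

\begin{definition}[Nucleus]
  A \emph{nucleus} on a frame $L$ is a closure operator $k : L \to L$ that
  preserves binary meets. The \emph{closed nucleus} of $u \in L$ is the map
  $\cn{u} : z \mapsto u \vee z$.
\end{definition}

Closed nuclei are Scott continuous. Under the pointwise order, the Scott
continuous nuclei form a frame, which is the patch frame when $L$ is spectral.
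Its joins are described by the following result of \citet{mhe-injective}, of
which a direct proof is given by \citet[Section~7]{aet}.

\begin{theorem}[Join formula]\label{thm:join}
  Let $(k_i)_{i \in I}$ be a family of Scott continuous nuclei on a frame. The
  finite compositions $k_{i_n} \circ \cdots \circ k_{i_1}$, with $n \ge 0$, form
  a directed family, and the join of the $k_i$ is the pointwise join of this
  family.
\end{theorem}

In particular, $\bigvee_i \cn{u_i} = \cn{\bigvee_i u_i}$. We say that a subset
$\cA$ of a frame is \emph{invariant} under a nucleus $k$ if
$k(\cA) \subseteq \cA$. The next lemma is a form of the join induction of
\citet{mhe-joins}.

\begin{lemma}\label{lem:invariance}
  If a Scott closed subset $\cA$ of a frame is invariant under each member of a
  family of Scott continuous nuclei, then it is invariant under their join.
\end{lemma}
\begin{proof}
  Let $z \in \cA$. By induction on length, every finite composition sends $z$
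  into $\cA$. By Theorem~\ref{thm:join}, the value of the join at $z$ is the
  directed join of these elements.
\end{proof}

We shall need this only for closed nuclei, in the following relative form.

\begin{corollary}\label{cor:invariance}
  Let $\cA$ be a Scott closed subset of a frame $L$, let $w \in \cA$, and let
  $(u_i)_{i \in I}$ be a family in $L$. Suppose that $z \vee u_i \in \cA$
  whenever $i \in I$ and $w \le z \in \cA$. Then $w \vee \bigvee_i u_i \in \cA$.
\end{corollary}
\begin{proof}
  The set $\{ z \mid w \vee z \in \cA \}$ is Scott closed, contains the bottom
  element, and is invariant under each $\cn{u_i}$. By
  Lemma~\ref{lem:invariance}, it is invariant under $\cn{\bigvee_i u_i}$, and so
  it contains $\bigvee_i u_i$.
\end{proof}

\section{Translates of a dense open set}\label{sec:translates}

\begin{convention}\label{conv:gamma}
  We fix a number $\varepsilon \in (0,1]$ and a dense open set
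  $\Gamma \subseteq X$ with $\lambda(\Gamma) = \varepsilon$.
\end{convention}

To obtain such a set, cover a countable dense set by an open set of measure less
than $\varepsilon$, and add to it the open set of sequences whose binary value
is less than $c$. The measure of the union depends continuously on
$c \in [0,1]$, and so it takes the value $\varepsilon$.

Notice that $s \in \Gamma + t$ if and only if $t \in \Gamma + s$. Moreover, for
compact $K$, the set $\{ t \mid K \subseteq \Gamma + t \}$ is open, by the tube
lemma. We recall Steinhaus's theorem, whose proof is short for the Cantor space.

\begin{lemma}\label{lem:steinhaus}
  If $A, B \subseteq X$ are measurable and of positive measure, then $A + B$ has
  nonempty interior.
\end{lemma}
\begin{proof}
  By outer regularity, a set of positive measure fills more than half of some
  cylinder. It then also fills more than half of one of the two halves of that
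  cylinder. Hence there are words $u, v$ of the same length such that $A$ fills
  more than half of the cylinder $[u]$ and $B$ fills more than half of $[v]$.
  For $z \in [u+v]$, the set $z + B$ fills more than half of $[u]$, so it meets
  $A$. Thus $[u+v] \subseteq A + B$.
\end{proof}

\begin{definition}[Exceptional set]
  The \emph{exceptional set} of a self-supporting closed set $F$ is
  \[
    N(F) \quad\is\quad
    \{ s \in X \mid F \cap (\Gamma + s) \text{ is not dense in } F \}.
  \]
\end{definition}

\begin{lemma}\label{lem:exceptional}
  The set $N(F)$ is null.
\end{lemma}
\begin{proof}
  It is the union, over the countably many $K \in \KX$ that meet $F$, of the
  closed sets
  \[ Z_K \quad\is\quad \{ s \mid s + t \notin \Gamma
     \text{ for all } t \in F \cap K \}. \]
  The set $Z_K + (F \cap K)$ misses the dense set $\Gamma$, so its interior is
  empty. Since $\lambda(F \cap K) > 0$, Lemma~\ref{lem:steinhaus} gives
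  $\lambda(Z_K) = 0$.
\end{proof}

\begin{definition}[Admissible compact open]
  We call $K \in \KX$ \emph{$F$-admissible} if $K \subseteq \Gamma + t$ for some
  $t \in F$.
\end{definition}

\begin{lemma}\label{lem:extension}
  Let $F$ be self-supporting, let $K$ be $F$-admissible, and let $S$ be a finite
  subset of $X \setminus N(F)$. Then $K \cup S$ is contained in an
  $F$-admissible compact open.
\end{lemma}
\begin{proof}
  The set $\{ t \in F \mid K \subseteq \Gamma + t \}$ is nonempty and open in
  $F$. For each $s \in S$, the set $F \cap (\Gamma + s)$ is dense and open in
  $F$. These finitely many sets therefore have a common point $t$. Then
  $K \cup S \subseteq \Gamma + t$, and we enlarge $K$ by a compact open
  neighbourhood of $S$ inside $\Gamma + t$.
\end{proof}

\section{A dcpo over the Cantor space}\label{sec:dcpo}

We now construct a dcpo in which a point of $X$ is approximated in two steps.
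First one chooses a null set to be ignored, and then one chooses a sequence that
converges to the point while avoiding that null set.

\subsection{The order}

An \emph{ideal of null sets} is a nonempty set $J \subseteq \Null$ closed under
subsets and finite unions. Examples are $\Null$ itself and, for $p \in \Null$,
the set $\down p$ of all subsets of $p$.

\begin{definition}[Approach]
  An \emph{approach} is a triple $a = (s,p,\sigma)$, where $s \in X$,
  $p \in \Null$, and $\sigma = (\sigma_n)_{n \in \mathbb{N}}$ is a sequence in
  $X \setminus p$ converging to $s$.
\end{definition}

\begin{definition}[The poset $E$]\label{defn:E}
  The set $E$ has two kinds of elements:
  \begin{itemize}
    \item \emph{points} $(s,J)$, where $s \in X$ and $J$ is an ideal of null
      sets;
    \item \emph{stages} $(a,n)$, where $a$ is an approach and
      $n \in \mathbb{N}$.
  \end{itemize}
  We write $\top_s$ for the point $(s,\Null)$. The order consists of exactly the
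  following relations, in which $a = (s,p,\sigma)$:
  \begin{align*}
    (s,J) &\le (s,J')        && \text{if } J \subseteq J', &
    (a,n) &\le (a,m)         && \text{if } n \le m, \\
    (a,n) &\le (s,J)         && \text{if } p \in J, &
    (a,n) &\le \top_{\sigma_m} && \text{if } n \le m.
  \end{align*}
\end{definition}

This is a partial order in which the points form an upper set and the maximal
elements are the $\top_s$.

\begin{lemma}\label{lem:scott-open}
  The poset $E$ is a dcpo. An upper set $W \subseteq E$ is Scott open if and
  only if it satisfies the following conditions.
  \begin{enumerate}[label={$(\mathsf{O\arabic*})$}, leftmargin=4em]
    \item\label{O1} If $(s,J) \in W$, then $(s,\down p) \in W$ for some
      $p \in J$.
    \item\label{O2} If $(s,\down p) \in W$ and $a = (s,p,\sigma)$ is an
      approach, then $(a,n) \in W$ for some $n$.
  \end{enumerate}
\end{lemma}
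\begin{proof}
  Consider a directed subset of $E$. If it contains a point, then its points are
  cofinal in it. They have the form $(s,J_i)$ for a single $s$ and a directed
  family of ideals, and the join is $(s,\bigcup_i J_i)$.

  Otherwise, it consists of stages of a single approach $a = (s,p,\sigma)$. If
  it is finite, it has a greatest element. If it is infinite, its upper bounds
  are the $(s,J)$ with $p \in J$, together with the $\top_{s'}$ such that
  $\sigma_m = s'$ for infinitely many $m$. In the latter case $s' = s$, since
  $\sigma$ converges to $s$. Hence the join is $(s,\down p)$.

  This description of directed joins shows that the two conditions are
  sufficient. They are necessary because $(s,J)$ is the directed join of the
  $(s,\down p)$ with $p \in J$, and $(s,\down p)$ is the join of the chain
  $(a,n)_{n \in \mathbb{N}}$.
\end{proof}

\subsection{The valuation \texorpdfstring{$\nu$}{nu}}

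\begin{definition}[Trace]
  The \emph{trace} of $W \in \opens{E}$ is
  $\tr(W) \is \{ s \in X \mid \top_s \in W \}$.
\end{definition}

\begin{lemma}\label{lem:trace}
  For any $W \in \opens{E}$ and $s \in \tr(W)$, there are $p \in \Null$ and
  $K \in \KX$ with $s \in K$ and $K \setminus p \subseteq \tr(W)$.
\end{lemma}
\begin{proof}
  By \ref{O1}, there is $p \in \Null$ with $(s,\down p) \in W$. If no $K$ works
  for this $p$, we can choose a sequence $\sigma$ converging to $s$ all of whose
  terms lie outside $p \cup \tr(W)$. Then $a \is (s,p,\sigma)$ is an approach,
  and \ref{O2} gives $n$ with $(a,n) \in W$. Since
  $(a,n) \le \top_{\sigma_n}$, we get $\sigma_n \in \tr(W)$, which is a
  contradiction.
\end{proof}

\begin{lemma}\label{lem:nu}
  Traces are measurable, and $\nu(W) \is \lambda(\tr(W))$ defines a continuous
  probability valuation on $E$.
\end{lemma}
\begin{proof}
  Let $\ess(W)$ be the union of all $K \in \KX$ such that $K \setminus \tr(W)$
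  is null. This open set is monotone in $W$. It contains $\tr(W)$ by
  Lemma~\ref{lem:trace}, and the difference is null because $\KX$ is countable.
  Hence $\tr(W)$ is measurable and $\nu(W) = \lambda(\ess(W))$. Since $\tr$ is
  an inverse image map, $\nu$ is a probability valuation. For a directed family
  $(W_i)_{i \in I}$ we have
  \begin{align*}
    \nu\Bigl(\bigcup_i W_i\Bigr)
      &\quad\le\quad \lambda\Bigl(\bigcup_i \ess(W_i)\Bigr)
        && [\tr(W_i) \subseteq \ess(W_i)] \\
      &\quad=\quad \sup_i \lambda(\ess(W_i))
        && [\text{directed union of open sets}] \\
      &\quad=\quad \sup_i \nu(W_i),
  \end{align*}
  and the reverse inequality holds by monotonicity.
\end{proof}

\subsection{Two families of Scott open sets}

The first family comes from the open subsets of $X$.

\begin{definition}[Span]
  The \emph{span} of $e \in E$ is $\spn(e) \is \{ s \mid e \le \top_s \}$. For
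  an open set $O \subseteq X$, we put
  $\Box O \is \{ e \in E \mid \spn(e) \subseteq O \}$.
\end{definition}

The span of a point $(s,J)$ is $\{s\}$, and that of a stage $((s,p,\sigma),n)$
is $\{s\} \cup \{ \sigma_m \mid m \ge n \}$. Spans are therefore countable and
compact, and they shrink as one goes up in $E$.

\begin{lemma}\label{lem:box}
  The set $\Box O$ is Scott open, has trace $O$, and is the directed union of
  the sets $\Box K$ with $K \in \KX$ and $K \subseteq O$.
\end{lemma}
\begin{proof}
  It is an upper set with trace $O$, and \ref{O1} is immediate. Condition
  \ref{O2} holds because a sequence converging to a point of $O$ is eventually
  in $O$. The last claim follows from the compactness of spans.
\end{proof}

The second family comes from the null sets.

\begin{definition}[Block]
  For $s \in X$ and $r \in \Null$, the \emph{block} $B(s,r)$ consists of the
  points $(s,J)$ with $r \in J$ and of all stages of the approaches
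  $(s,p,\sigma)$ with $r \subseteq p$. We put
  \[ G_r \quad\is\quad \bigcup_{s \in X \setminus r} B(s,r). \]
\end{definition}

\begin{lemma}\label{lem:block}
  Let $s \in X$ and $r \in \Null$.
  \begin{enumerate}
    \item\label{block:up} Every element above an element of $B(s,r)$ either lies
      in $B(s,r)$ or is of the form $\top_{s'}$ with $s' \notin r$.
    \item\label{block:add} If $W \in \opens{E}$ and
      $X \setminus r \subseteq \tr(W)$, then $W \cup B(s,r)$ is Scott open.
    \item\label{block:G} The set $G_r$ is Scott open and has trace
      $X \setminus r$.
    \item\label{block:anti} If $r \subseteq r' \in \Null$, then
      $G_{r'} \subseteq G_r$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The first three kinds of relations in Definition~\ref{defn:E} do not lead out
  of a block. The fourth leads to some $\top_{\sigma_m}$ with
  $\sigma_m \notin p \supseteq r$. This proves (\ref{block:up}), from which it
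  follows that the sets in (\ref{block:add}) and (\ref{block:G}) are upper sets.

  The block $B(s,r)$ satisfies \ref{O1}, with $p \is r$. It satisfies \ref{O2}
  because $(s,\down p) \in B(s,r)$ means that $r \subseteq p$. Both conditions
  are preserved by unions, so the two upper sets are Scott open. The only
  maximal element of $E$ in $B(s,r)$ is $\top_s$, which gives the trace of
  $G_r$. Lastly, (\ref{block:anti}) follows from $B(s,r') \subseteq B(s,r)$.
\end{proof}

\section{A valuation on the frame of Scott open sets}\label{sec:mu}

From now on, $D$ denotes the frame $\opens{E}$. We use calligraphic letters for
subsets of $D$.

\subsection{A decreasing family of valuations}

\begin{definition}
  For $r \in \Null$, we define $f_r : X \to D$ by
  \[ f_r(t) \quad\is\quad G_r \cup \Box(\Gamma + t). \]
\end{definition}

\begin{lemma}\label{lem:f-continuous}
  Each $f_r$ is continuous with respect to the Scott topology of $D$. If
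  $r \subseteq r'$, then $f_{r'}(t) \subseteq f_r(t)$ for all $t$.
\end{lemma}
\begin{proof}
  Let $\cH \subseteq D$ be Scott open with $f_r(t) \in \cH$. By
  Lemma~\ref{lem:box}, we have $G_r \cup \Box K \in \cH$ for some compact open
  $K \subseteq \Gamma + t$. The open neighbourhood
  $\{ t' \mid K \subseteq \Gamma + t' \}$ of $t$ is then mapped into $\cH$. The
  second claim is Lemma~\ref{lem:block}(\ref{block:anti}).
\end{proof}

Hence $\mu_r \is (f_r)_*\lambda$ is a continuous probability valuation on $D$,
and these valuations decrease as $r$ grows. On each open set, they eventually
stop decreasing:

\begin{lemma}\label{lem:stabilize}
  For a Scott closed set $\cB \subseteq D$, put
  \[ \Phi(\cB) \quad\is\quad \bigcup_{r \in \Null} f_r^{-1}(\cB). \]
  There is $r_0 \in \Null$ such that $\Phi(\cB) = f_r^{-1}(\cB)$ for every null
  set $r \supseteq r_0$. In particular, $\Phi(\cB)$ is closed.
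\end{lemma}
\begin{proof}
  The sets $f_r^{-1}(\cB)$ are closed, and they increase with $r$ because $\cB$
  is a lower set. Take a countable dense subset $T$ of $\Phi(\cB)$. For each
  $t \in T$, choose $r_t \in \Null$ with $f_{r_t}(t) \in \cB$, and let $r_0$ be
  the union of the $r_t$. For $r \supseteq r_0$, the closed set $f_r^{-1}(\cB)$
  contains $T$, and hence it contains $\Phi(\cB)$.
\end{proof}

\begin{definition}[The valuation $\mu$]\label{defn:mu}
  For a Scott open set $\cH \subseteq D$, we put
  \[
    \mu(\cH) \quad\is\quad \inf_{r \in \Null} \mu_r(\cH)
             \quad=\quad 1 - \lambda(\Phi(D \setminus \cH)).
  \]
\end{definition}

\begin{lemma}\label{lem:mu-valuation}
  The map $\mu$ is a probability valuation on $D$.
\end{lemma}
\begin{proof}
  Each instance of the axioms involves finitely many open sets. By
  Lemma~\ref{lem:stabilize}, $\mu$ agrees on these with a single $\mu_r$.
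\end{proof}

This argument does not give continuity, because an uncountable family of open
sets calls for uncountably many null sets $r_0$. We show next that all of them
can be replaced by a single exceptional set.

\subsection{Absorption of null sets}\label{subsec:absorption}

In this subsection, we fix a self-supporting closed set $F \subseteq X$ and a
Scott closed set $\cB \subseteq D$. We put $q \is N(F)$, which is null by
Lemma~\ref{lem:exceptional}, and
\[
  \cA \quad\is\quad
  \{ W \in D \mid W \cup \Box(\Gamma + t) \in \cB \text{ for all } t \in F \}.
\]
The set $\cA$ is Scott closed, being an intersection of inverse images of $\cB$
under closed nuclei. Membership in it can be tested on compact opens.

\begin{lemma}\label{lem:basic-test}
  We have $W \in \cA$ if and only if $W \cup \Box K \in \cB$ for every
  $F$-admissible $K$.
\end{lemma}
\begin{proof}
  The forward direction holds because $\cB$ is a lower set. The converse follows
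  from Lemma~\ref{lem:box}, since $\cB$ is closed under directed unions.
\end{proof}

\begin{lemma}[Adding one block]\label{lem:one-block}
  Let $r \supseteq q$ be a null set, and let $W \in \cA$ satisfy
  $X \setminus r \subseteq \tr(W)$. Then $W \cup B(s,r) \in \cA$ for every
  $s \in X \setminus q$.
\end{lemma}
\begin{proof}
  The set $W \cup B(s,r)$ is Scott open by
  Lemma~\ref{lem:block}(\ref{block:add}). Let $K$ be $F$-admissible. By
  Lemma~\ref{lem:basic-test}, it is enough to show that
  $W \cup B(s,r) \cup \Box K \in \cB$.

  By Lemma~\ref{lem:extension}, there is an $F$-admissible
  $K_1 \supseteq K \cup \{s\}$. For each finite set $S \subseteq X \setminus q$,
  define
  \[
    W_S \quad\is\quad
    W \cup \{ e \in B(s,r) \mid \spn(e) \subseteq K_1 \cup S \}.
  \]
  We claim that $W_S$ is Scott open. An element above a member of the second set
  either lies in $B(s,r)$, and then its span is again contained in $K_1 \cup S$,
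  or is some $\top_{s'}$ with $s' \notin r$, and then it lies in $W$. So $W_S$
  is an upper set. Conditions \ref{O1} and \ref{O2} hold at the points of $W$,
  and it remains to check them at the points of $B(s,r)$. All of these belong to
  $W_S$, since $s \in K_1$. In particular $(s,\down r) \in W_S$, which gives
  \ref{O1}. If $r \subseteq p$ and $a = (s,p,\sigma)$ is an approach, then
  $(a,n) \in B(s,r)$ for all $n$. Its span is contained in the neighbourhood
  $K_1$ of $s$ for large $n$, which gives \ref{O2}.

  The sets $W_S$ form a directed family with union $W \cup B(s,r)$. Indeed, for
  $e \in B(s,r)$, the set $\spn(e) \setminus K_1$ is finite and disjoint from
  $r$, and hence from $q$.

  For each $S$, Lemma~\ref{lem:extension} gives an $F$-admissible
  $K_2 \supseteq K_1 \cup S$, and we have
  \[ W_S \cup \Box K \quad\subseteq\quad W \cup \Box K_2 \quad\in\quad \cB. \]
  Thus every $W_S \cup \Box K$ lies in $\cB$, and so does their directed union
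  $W \cup B(s,r) \cup \Box K$.
\end{proof}

The compact opens $K_2$ in this proof are not required to form a directed
family. Only the sets $W_S$ are, and these add nothing to $W$ outside a single
block. We now pass from one block to all of them.

\begin{lemma}[Adding all blocks]\label{lem:all-blocks}
  Let $r \supseteq q$ be a null set, and let $W \in \cA$ satisfy
  $X \setminus r \subseteq \tr(W)$. Then
  \[ W \cup \bigcup_{s \in X \setminus q} B(s,r) \quad\in\quad \cA. \]
\end{lemma}
\begin{proof}
  For $s \in X \setminus q$, put $u_s \is W \cup B(s,r) \in D$. Any
  $Z \in \cA$ containing $W$ satisfies the hypothesis of
  Lemma~\ref{lem:one-block}, so that $Z \cup u_s = Z \cup B(s,r) \in \cA$. The
  claim follows from Corollary~\ref{cor:invariance}.
\end{proof}

\begin{theorem}[Absorption]\label{thm:absorption}
  Let $F \subseteq X$ be a self-supporting closed set and let $\cB \subseteq D$
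  be Scott closed. If $F \subseteq \Phi(\cB)$, then $f_{N(F)}(t) \in \cB$ for
  every $t \in F$.
\end{theorem}
\begin{proof}
  Let $q$ and $\cA$ be as above. By Lemma~\ref{lem:stabilize}, there is a null
  set $r \supseteq q$ with $F \subseteq f_r^{-1}(\cB)$, which says that
  $G_r \in \cA$. Applying Lemma~\ref{lem:all-blocks} to $r$ and $G_r$, we get
  \[
    W_1 \quad\is\quad G_r \cup \bigcup_{s \in X \setminus q} B(s,r)
        \quad\in\quad \cA.
  \]
  The trace of $W_1$ contains $X \setminus q$. We can therefore apply
  Lemma~\ref{lem:all-blocks} a second time, now to the null set $q$ and to
  $W_1$, and this gives $W_1 \cup G_q \in \cA$. Hence $G_q \in \cA$, which is
  the desired conclusion.
\end{proof}

\subsection{Continuity of \texorpdfstring{$\mu$}{mu}}

What matters in Theorem~\ref{thm:absorption} is that the null set $N(F)$ does
not depend on $\cB$.

\begin{theorem}\label{thm:mu-continuous}
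  The valuation $\mu$ is continuous.
\end{theorem}
\begin{proof}
  Let $(\cH_i)_{i \in I}$ be a directed family of Scott open subsets of $D$ with
  union $\cH$. Let $\cB_i$ and $\cB$ be the respective complements, so that
  $\cB = \bigcap_i \cB_i$. The closed sets $\Phi(\cB_i)$ form a filtered family.
  By Lemma~\ref{lem:support}, their intersection has a self-supporting closed
  subset $F$ with
  \[ \lambda(F) \quad=\quad \inf_i \lambda(\Phi(\cB_i)). \]
  By Theorem~\ref{thm:absorption}, we have $f_{N(F)}(t) \in \cB_i$ for all
  $t \in F$ and all $i \in I$. Hence $f_{N(F)}$ maps $F$ into $\cB$, and so
  $F \subseteq \Phi(\cB)$. Therefore
  \begin{align*}
    \mu(\cH)
      &\quad=\quad 1 - \lambda(\Phi(\cB))
        && [\text{Definition~\ref{defn:mu}}] \\
      &\quad\le\quad 1 - \lambda(F)
        && [F \subseteq \Phi(\cB)] \\
      &\quad=\quad \sup_i \bigl(1 - \lambda(\Phi(\cB_i))\bigr)
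        && [\text{choice of } F] \\
      &\quad=\quad \sup_i \mu(\cH_i).
  \end{align*}
  The reverse inequality holds by monotonicity.
\end{proof}

\section{The failure of commutativity}\label{sec:failure}

\subsection{The two iterated integrals}

\begin{theorem}\label{thm:counterexample}
  The continuous probability valuations $\mu$ on $D$ and $\nu$ on $E$, and the
  Scott open set $M_E \subseteq D \times E$, satisfy
  \[
    (\mu \ltimes \nu)(M_E) = 1
    \qquad\text{and}\qquad
    (\mu \rtimes \nu)(M_E) = \varepsilon.
  \]
  In particular, the monad $\Val$ on $\Dcpo$ is not commutative.
\end{theorem}
\begin{proof}
  The section of $M_E$ at $W \in D$ is $W$ itself. Every $f_r(t)$ contains
  $G_r$, so $\nu(f_r(t)) = 1$. For $c < 1$, the Scott open set
  $\{ W \mid \nu(W) > c \}$ thus has value $1$ under every $\mu_r$, and hence
  under $\mu$. This gives
  \[ (\mu \ltimes \nu)(M_E) \quad=\quad \int_D \nu(W) \dd\mu(W) \quad=\quad 1. \]

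  The section of $M_E$ at $e \in E$ is $\eta(e)$. Let $s \in X$. For any null
  set $r$ containing $s$, we have $\top_s \notin G_r$, so that
  \[
    f_r^{-1}(\eta(\top_s))
    \quad=\quad \{ t \mid s \in \Gamma + t \}
    \quad=\quad \Gamma + s.
  \]
  Such $r$ are cofinal in $\Null$, so $\mu(\eta(\top_s)) = \varepsilon$. The
  trace of the Scott open set $\{ e \mid \mu(\eta(e)) > c \}$ is therefore $X$
  if $c < \varepsilon$, and is empty otherwise. This gives
  \[
    (\mu \rtimes \nu)(M_E) \quad=\quad \int_E \mu(\eta(e)) \dd\nu(e)
    \quad=\quad \varepsilon.
  \]
  For the last claim, take any $\varepsilon < 1$ in
  Convention~\ref{conv:gamma}.
\end{proof}

\begin{remark}\label{rmk:borel}
  Both valuations extend to Borel probability measures for the Scott topologies.
  For $\nu$, take the image of $\lambda$ under the map $s \mapsto \top_s$, which
  is measurable by Lemma~\ref{lem:nu}. For $\mu$, consider the subsets of $D$
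  whose inverse image under $f_r$ is one and the same Borel set for all
  sufficiently large $r$. They form a $\sigma$-algebra, since $\Null$ is closed
  under countable unions, and they include the Scott closed sets by
  Lemma~\ref{lem:stabilize}. The measure of the eventual inverse image is
  countably additive and extends $\mu$. So commutativity is not restored by
  restricting to valuations that come from measures.
\end{remark}

\subsection{The possible values of the iterated integrals}

Let $L \is D \times \opens{D}$. This is a spatial frame, namely the topology of
the disjoint union of the Scott spaces of $E$ and $D$. By
Lemma~\ref{lem:membership}, the set
\[
  R \quad\is\quad
  \bigl\{ \bigl((W,\cH),(W',\cH')\bigr) \in L \times L \bigm| W \in \cH' \bigr\}
\]
is Scott open. Neither $L$ nor $R$ depends on $\varepsilon$ or $\Gamma$.

\begin{lemma}\label{lem:self}
  Whenever $0 < \beta \le \alpha \le 1$, there is a continuous probability
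  valuation $\xi$ on $L$ with $(\xi \ltimes \xi)(R) = \alpha$ and
  $(\xi \rtimes \xi)(R) = \beta$.
\end{lemma}
\begin{proof}
  Construct $\mu$ with $\varepsilon \is \beta/\alpha$, and put
  \[
    \mu' \is \alpha\mu + (1-\alpha)\delta_{\emptyset},
    \qquad
    \nu' \is \eta_*\nu,
    \qquad
    \xi \is \mu' \ltimes \nu'.
  \]
  These are continuous probability valuations on $D$, $\opens{D}$ and $L$
  respectively, and the images of $\xi$ under the two projections are $\mu'$ and
  $\nu'$. For $x = (W,\cH)$, we have
  $\xi(R_x) = \nu'\{ \cH' \mid W \in \cH' \} = \nu(W)$. Since
  $\nu(\emptyset) = 0$, Theorem~\ref{thm:counterexample} gives
  \[
    (\xi \ltimes \xi)(R) \quad=\quad \int_D \nu(W) \dd\mu'(W)
    \quad=\quad \alpha.
  \]
  For $y = (W',\cH')$, we have $\xi(R^y) = \mu'(\cH')$, and so
  \begin{align*}
    (\xi \rtimes \xi)(R)
      &\quad=\quad \int_E \mu'(\eta(e)) \dd\nu(e)
        && [\text{change of variables}] \\
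      &\quad=\quad \alpha \int_E \mu(\eta(e)) \dd\nu(e)
        && [\emptyset \notin \eta(e)] \\
      &\quad=\quad \alpha\varepsilon
        && [\text{Theorem~\ref{thm:counterexample}}]
  \end{align*}
  which is $\beta$.
\end{proof}

\begin{theorem}\label{thm:main}
  For real numbers $\alpha$ and $\beta$, the following statements are
  equivalent.
  \begin{enumerate}
    \item\label{main:general} There are continuous probability valuations
      $\rho_1$ and $\rho_2$ on dcpos $P$ and $Q$, and a Scott open set
      $U \subseteq P \times Q$, with $(\rho_1 \ltimes \rho_2)(U) = \alpha$ and
      $(\rho_1 \rtimes \rho_2)(U) = \beta$.
    \item\label{main:self} There are a continuous probability valuation $\xi$ on
      the spatial frame $L$ and a Scott open set $U \subseteq L \times L$ with
      $(\xi \ltimes \xi)(U) = \alpha$ and $(\xi \rtimes \xi)(U) = \beta$.
    \item\label{main:values} Either $\alpha = \beta = 0$, or
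      $\alpha, \beta \in (0,1]$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  The implication $(\ref{main:self}) \to (\ref{main:general})$ is trivial, and
  $(\ref{main:general}) \to (\ref{main:values})$ is Lemma~\ref{lem:vanish}.
  Assume (\ref{main:values}). If $\alpha = \beta = 0$, take $U \is \emptyset$
  and any point mass. If $0 < \beta \le \alpha$, take $U \is R$ and use
  Lemma~\ref{lem:self}. If $0 < \alpha < \beta$, take the transpose of $R$,
  which exchanges the two iterated integrals, and use Lemma~\ref{lem:self} with
  the roles of $\alpha$ and $\beta$ reversed.
\end{proof}

\subsection{Central valuations}

A valuation $\rho \in \Val(Q)$ is \emph{central} if
$\rho' \ltimes \rho = \rho' \rtimes \rho$ for every dcpo $P$ and every
$\rho' \in \Val(P)$. It is \emph{point-continuous} if, whenever $c < \rho(W)$,
there is a finite set $A \subseteq W$ such that $c < \rho(W')$ for every open
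$W' \supseteq A$. Point-continuous valuations are central~\citep{jlmz,jmz}. Our
construction separates the central valuations from the classes on either side of
them.

\begin{corollary}\label{cor:central}
  There is a continuous valuation on a dcpo that is not central, and there is a
  central one that is not point-continuous.
\end{corollary}
\begin{proof}
  The first claim is Theorem~\ref{thm:counterexample}. For the second, let $E_0$
  be defined like $E$, with $\{\emptyset\}$ in place of $\Null$. The proofs of
  Lemmas~\ref{lem:scott-open}, \ref{lem:trace} and~\ref{lem:box} are unchanged,
  and Lemma~\ref{lem:trace} now says that $s \mapsto \top_s$ is continuous. Let
  $\nu_0$ be the image of $\lambda$ under this map.

  The spans of finitely many elements of $E_0$ form a countable set, which lies
  in an open set $O$ with $\lambda(O) < 1/2$. Every finite subset of $E_0$ thus
  lies in a Scott open set $\Box O$ with $\nu_0(\Box O) < 1/2$. As
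  $\nu_0(E_0) = 1$, the valuation $\nu_0$ is not point-continuous.

  For centrality, we argue as \citet{jmz} do for images of valuations on
  core-compact spaces. Let $\rho' \in \Val(P)$, let $U \subseteq P \times E_0$
  be Scott open, and put $U' \is \{ (x,s) \mid (x,\top_s) \in U \}$. Each
  section $U'_x$ is open. For $K \in \KX$, the set
  $A_K \is \{ x \mid K \subseteq U'_x \}$ is Scott open by compactness. Hence
  $U' = \bigcup_K A_K \times K$ is open in the product topology. The iterated
  integrals of $U$ against $\rho'$ and $\nu_0$ are those of $U'$ against $\rho'$
  and $\lambda$. These agree, because \eqref{eq:fubini} holds for continuous
  valuations on any two spaces and any set open in the product
  topology~\citep{jones-thesis,fpr}.
\end{proof}

\section{Summary and discussion}

We have shown that the probabilistic powerdomain is not a commutative monad on
$\Dcpo$. A semantics in arbitrary dcpos that is to validate the exchange of
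independent random choices therefore cannot admit all continuous valuations, so
that some restriction of the kind made by \citet{jlmz} and \citet{gjt} is
unavoidable. The failure is robust in three respects:
\begin{enumerate}
  \item No quantitative remnant of Fubini's equation survives. By
    Theorem~\ref{thm:main}, the only relation between the two iterated integrals
    is that they vanish together.
  \item It occurs on a spatial frame, for two draws from a single valuation.
    Hence it persists in any class of dcpos that contains the spatial frames,
    such as the complete lattices or the bounded-complete dcpos.
  \item It occurs for valuations that extend to Borel measures
    (Remark~\ref{rmk:borel}), and its proof uses neither a well-ordering of the
    continuum nor a non-measurable set of reals.
\end{enumerate}

In the work of \citet{aet}, finite compositions and small bases are what make
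the patch frame available without resizing. In our argument, the countable basis
yields one null set in place of a large family of them
(Lemmas~\ref{lem:exceptional} and~\ref{lem:basic-test}), and finite compositions
carry a large join into a Scott closed set (Lemma~\ref{lem:all-blocks}). We use
neither their type-theoretic setting nor the universal property of the patch.

Our dcpos are uncountable and were designed for the purpose. We do not know
whether \eqref{eq:fubini} can fail for countable dcpos, or for those generated
from flat domains by products, function spaces and $\Val$. In view of
Corollary~\ref{cor:central}, it would also be useful to have an intrinsic
description of the central valuations.

\end{document}
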